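# The lifted TASEP away from the critical pullback

Claude

*Autonomous unpublished manuscript*

**Abstract.** The lifted TASEP is an exclusion process on a ring in which only a marked particle moves, the mark being handed on by a local rule with a parameter $\alpha$. Essler and Krauth predicted that $N$ particles equilibrate in order $N^{5/2}$ steps whenever $\alpha$ differs from the density. We prove that this is the order of the mixing time and that there is no cutoff. The proof has parallels with the analysis of growth at a marked point, developed by Curien and Marzouk for Rémy's diffusion.

## 1 Introduction

This paper concerns the time that a Markov chain of marked particle configurations, the lifted TASEP, needs to reach equilibrium. We determine its order for all values of the parameter but one. We start with the chain and the result, and then compare the proof with the study of growing trees.

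### 1.1 Push & pullback

A **state** is a configuration of $N$ particles on $\mathbb Z/L\mathbb Z$, at most one per site, with one particle **marked**. Given $\alpha\in(0,1)$, a step of the **lifted TASEP** $(X_t)_{t\ge0}$ has two parts.

- **Push.** If the site to the right of the marked particle is empty, this particle jumps there. Otherwise it passes the mark to the particle on that site.
- **Pullback.** With probability $\alpha$, the mark then goes to the nearest particle on its left.

Both operations permute the states, so the transition matrix $P$ preserves the uniform law $\pi$. We set
$$d(t)=\max_\zeta\|P^t(\zeta,\cdot)-\pi\|_{\rm TV},\qquad t_{\rm mix}(\varepsilon)=\min\{t:d(t)\le\varepsilon\}.$$

#### The Essler–Krauth prediction

Essler & Krauth [EK24] introduced this chain as a solvable model of event-chain Monte Carlo. They found that $\alpha=N/L$ is a critical value, and that for any other $\alpha$ the relaxation takes order $N^{5/2}$ steps; see also [EGK25]. Their evidence consists of simulations of particular observables and numerical solutions of the Bethe equations for particular eigenvalues. It does not exclude slower modes, and they call for a rigorous analysis. We know of no earlier proof of a polynomial upper bound in this regime.

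**Theorem 1.1 (Mixing away from criticality).** *Fix $\rho,\alpha\in(0,1)$ with $\alpha\ne\rho$, and let $N,L\to\infty$ with $N/L=\rho$.*

1. *We have $\lim_{s\to0}\liminf_{N}d(\lfloor sN^{5/2}\rfloor)=1$.*
2. *For every $s>0$ there is $c(s)>0$ such that, for $N$ large and all states $\zeta,\zeta'$,*
$$\|P^t(\zeta,\cdot)-P^t(\zeta',\cdot)\|_{\rm TV}\le1-c(s)\qquad\text{for }t\ge sN^{5/2}.$$

*Consequently $t_{\rm mix}(\varepsilon)$ has order $N^{5/2}$ for every $\varepsilon\in(0,1)$, and there is no cutoff.*

The consequences follow because the maximal distance in the second item is submultiplicative in $t$ and bounds $d(t)$, while $s$ may be arbitrarily small. This distance also bounds $|z|^t$ for every eigenvalue $z\neq1$. The absolute spectral gap is thus at least $cN^{-5/2}$, and no mode is of a slower order than those found in [EK24, EGK25]. We do not bound the gap from above, and we do not treat $\alpha=\rho$.

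### 1.2 Growth at a marked point

In the version of Rémy's algorithm due to Bacher, Bodini, & Jacquot [BBJ17], a binary tree grows at a marked vertex. The mark climbs onto the new leaf, and with probability $1/2$ it is sent back to the last turn of its ancestral line. If turns are read as particles, this is a push followed by a pullback, on a word whose letters ahead of the mark are redrawn at each visit.

Our argument resembles in two respects the one by which Curien & Marzouk [CM26] prove that the scaling limit of this chain is ergodic.

- They write the growth as a deterministic function of the initial tree and a driving noise, valid until the mark exits through the root. Here the function is a first passage time on a cylinder, and it is valid until the mark retreats around the ring (Section 2).
- They wait for a rare event in the noise to create a good subtree, which outgrows the rest and takes over. Here the rare event creates an exceptionally cheap path, which forces the optimal paths from all initial states to meet (Section 4.1).

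Two copies driven by the same noise then visit the same states, but with a random delay. We remove it by a mass transport argument (Sections 4.2 and 4.3). No theorem of [CM26] is used. The main external input is the scaling limit of a planar percolation model, stated in Section 3.1.

#### Related dynamics

For the **TASEP on a ring**, Schmid & Sly [SS22] proved that mixing takes order $N^{5/2}$ single updates, without cutoff. This is the closest earlier result. They too force geodesics on a cylinder to coalesce and then correct a delay, by a random extension and a time change. Our percolation differs in that paths can close up around the cylinder, and the passage time counts the turns of the mark rather than the steps of the chain. The use of the BK inequality against disjoint geodesics is familiar from Basu, Hoffman, & Sly [BHS22].

The **true self-avoiding walk** was related to the lifted TASEP by Massoulié, Erignoux, Toninelli, & Krauth [METK25]. Their nearest-neighbour version of the chain displays the symmetry of Section 2.1. Attaching the noise to the cells that a walker fills goes back to Tóth & Werner [TW98].

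## 2 Preliminaries on the marked dynamics

Constants $c,C>0$ do not depend on $N$, which is always taken large. An event is **overwhelming** if it fails with probability $o(N^{-k})$ for every $k$.

### 2.1 Corners and the mirror image

Call a step a **move** if a particle jumps. Any other step either changes nothing or passes the mark to the right, in which case it is a **collision**. Deleting the steps that change nothing leaves the **skeleton**. Given the skeleton, each move lasts one step, and the collisions last independent geometric times on $\{1,2,\dots\}$ with success probability $\beta=1-\alpha$.

A corner is a particle followed by a hole. After a move, the next one occurs at the nearest corner on the left with probability $\alpha$, and at the nearest corner on the right otherwise. Reflecting the ring and exchanging particles with holes preserves corners. It therefore maps the sequence of moves with parameters $(N,\alpha)$ to that with parameters $(L-N,1-\alpha)$.

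When $\alpha>\rho$, which we call the **mirrored case**, we study the moves through this image, started at the first corner reached by the original chain. From now on $N,\rho,\alpha$ and the skeleton refer to the image, so that
$$\alpha<\rho$$
always holds. The symbols $X_t,P,\pi,\beta$ still refer to the original chain. Thus $\beta=1-\alpha$ in the direct case and $\beta=\alpha$ in the mirrored case. Put $M=L-N$ and $\mu=M/N$, so that $\mu<(1-\alpha)/\alpha$.

### 2.2 Growth on a cylinder

Number the particles by $\mathbb Z$, so that particle $j$ sits at $j+y_j$ modulo $L$. The **profile** $y$ is nondecreasing and satisfies $y_{j+N}=y_j+M$. The **label** $i$ is one of the numbers of the marked particle. The skeleton evolves as follows. If $y_i=y_{i+1}$, the label increases by one. Otherwise $y_i$ increases by one, together with its periodic copies, and the label then decreases by one with probability $\alpha$.

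A **cell** is a point $z=(j,v)$ of the cylinder $\mathbb Z^2/(N,M)\mathbb Z$, and its **height** is $\eta(z)=v-\mu j$. It is filled when $v\le y_j$. Initially filled cells are **old**, and the others are **new**. Since $y$ is nondecreasing, the heights $\eta(j,y_j)$ of the particles always differ by less than $M$.

Each move fills one new cell. We may therefore **flag** the cells independently with probability $\alpha$, and let the label decrease exactly when a flagged cell is filled. The same flags drive all **starts** $\xi=(y,i)$. We only use **low** starts, whose particles have heights in $[-N^{5/4},N^{5/4}]$.

For a new cell $z$, let $\lambda(z)$ be the label with which it is filled, and set $J(z)=\lambda(z)-i$. Let $D(z)$ be the number of earlier moves, and $F(z)$ the number of flagged cells that they filled. Let $Q(z)$ be the number of earlier collisions *of the original chain*. If $z_0$ is the first cell to be filled, then
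$$Q=\begin{cases}F+J&\text{in the direct case,}\\ D-F-\mu J-\eta(z)+\eta(z_0)+Q(z_0)&\text{in the mirrored case.}\end{cases}\tag{2.1}$$
Indeed, the number of collisions is the gain in label plus the number of moves followed by a pullback. In the mirrored case these are the moves at unflagged cells, and the original particle that moves at $(j,v)$ has number $-v=-\mu j-\eta$, up to a constant.

By the time the label has gained $N$, each $y_j$ has reached the former value of $y_{j+1}$. This takes at least $M$ moves. Applying this to the skeleton and to the original chain gives
$$J\le N(1+D/M),\qquad Q\le C(D+N).\tag{2.2}$$
In particular there is $c_1>0$ such that, for $t\ge N^2$, the first $t$ steps contain at least $c_1t$ moves with overwhelming probability.

### 2.3 The label is a passage time

A **path** takes unit steps to the left, $(j,v)\to(j-1,v)$, or down, $(j,v)\to(j,v-1)$. We write $n$ and $m$ for its numbers of left and down steps, and $e$ for the number of left steps that leave an unflagged cell.

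With independent flags on $\mathbb Z^2$, minimising $e$ is the Seppäläinen–Johansson model. By [Sep98], the minimum of $e$ for displacement $(kn,km)$, divided by $k$, tends to
$$\varphi(n,m)=\Big(\sqrt{(1-\alpha)n}-\sqrt{\alpha m}\Big)_+^2.$$

The **line** $\ell_h=\{z:h\le\eta(z)<h+1+\mu\}$ is itself a staircase path, and no path can jump over it. A **return** is a path with both ends on the same line. A start is **tame** if, during the first $N^4$ steps of its skeleton, the label never falls $N-1$ below its running maximum.

**Lemma 2.1 (No cheap detours).** *On an overwhelming event $\mathcal G$, all low starts are tame, and every return within $\{|\eta|\le N^4\}$ satisfies $e\ge cn-C\log^2N$.*

*Proof.* Fix a starting cell and a displacement $(n,m)$ with $n\le N$. The minimum of $e$ is a function of $n$ independent columns of flags, each of which affects it by at most one. Its mean is at least $\varphi(n,m)$ by subadditivity. By the bounded differences inequality, it falls below $\varphi(n,m)-\sqrt n\log N$ with probability at most $\exp(-2\log^2N)$.

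Only polynomially many choices have $|\eta|\le N^4$ and $\varphi>0$. Take a union bound, cut longer paths into pieces with $N$ left steps, and use the subadditivity of $\varphi$. On an overwhelming event, all paths in this region satisfy
$$e\ge\varphi(n,m)-(\sqrt n+n/\sqrt N)\log N.\tag{2.3}$$
Since $\varphi(1,\mu)>0$, the claim on returns follows.

Suppose that the label falls to $k-N+1$ from its running maximum $k$, and consider the first such time. For $k-N+1<j\le k$, the last departure from the label $j$ was to the left, and particle $j$ has not moved since. Hence $(j,y_j)$ is flagged. These cells lie on a path with $n=N-1$, $m\le M$ and $e=0$, contradicting (2.3). ∎

For a tame start, particle $k+1$ cannot move while the running maximum equals $k$. The maximal height thus gains at most $M$ between two records of the label. Below we only consider cells of height at most $2N^2$, and we follow the skeleton until the label has gained a further $N$. This takes $O(N^3)$ steps, so tameness applies throughout.

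**Proposition 2.2 (Variational formula).** *Let $(y,i)$ be a tame low start.*

1. *A path of new cells from $z$ to $z'$ satisfies $\lambda(z')\le\lambda(z)+Ne-n$.*
2. *Every new cell has $J\ge-N$. It has $J\le N$ if its right neighbour is old.*
3. *Every new cell $z$ is the end of a **tight** path of new cells, meaning that equality holds in item 1 at each step. This path starts at a cell $(j-1,y_j)$ and has heights at most $\eta(z)+M+\mu$.*

*Proof.* For item 1 it suffices to treat one step from $z=(j,v)$. Let $k=\lambda(z)$. Labels within a column are congruent modulo $N$, so tameness makes them nondecreasing in $v$. This settles down steps.

Whenever the mark passes from particle $j-1$ to particle $j$ after $z$ is filled, the cell $(j-1,v)$ is filled too. This happens at the first visit to the label $k+N$, so $\lambda(j-1,v)\le k+N-1$. If $z$ is flagged, the label drops to $k-1$ at once, and $(j-1,v)$ is filled before it comes back to $k$. Then $\lambda(j-1,v)\le k-1$.

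The lower bound in item 2 is tameness. The upper bound follows as above, since the mark passes to every particle from its left neighbour by the time the label reaches $i+N$.

For item 3, write $z=(k,v)$ with $k=\lambda(z)$. Let $z^*=(k+1,v')$ be the top filled cell of column $k+1$ when $z$ is filled, so that $v'\ge v$. Particle $k+1$ does not move until the label next equals $k+1$. Hence $(k,v),\dots,(k,v')$ all have label $k$, and the down steps between them are tight.

If $z^*$ is old, we start the path at $(k,v')$. Otherwise $\lambda(z^*)\le k+1$ by tameness, and there are two cases.

- If $\lambda(z^*)=k+1$, the label has since gone from $k+1$ to $k$ with no further move of particle $k+1$. So $z^*$ is flagged.
- If $\lambda(z^*)\le k+1-N$, then item 1 forces equality here and forces $z^*$ to be unflagged.

In both cases the left step from $z^*$ is tight, and we repeat the construction from $z^*$. It terminates because $z^*$ was filled before $z$. This also gives the bound on heights. ∎

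### 2.4 Merging two skeletons

Two starts **merge at** $z$ if their profiles agree just before $z$ is filled. They then make the same moves forever.

**Lemma 2.3 (Merging criterion).** *Consider two tame low starts and a line $\ell_h$, with $h\le N^{3/2}$, lying at least $N$ above both profiles. Above the line, $\lambda-\lambda'$ stays between its extreme values on the line. If it is constant on the line, then the starts merge at a cell of height at most $h+CN$, after $\ell_h$ has been filled.*

*Proof.* Take a tight path for $\lambda$ to a cell $z$ above the line, and let $p$ be its last cell on the line. Proposition 2.2 gives
$$(\lambda-\lambda')(z)\ge(\lambda-\lambda')(p).\tag{2.4}$$
Exchanging the two starts proves the first claim.

Suppose that the difference is constant. The constant is a multiple of $N$, so we may shift one initial label and assume that it is zero. Let $\underline y_j$ be the largest $v$ such that $(j,v)$ is old or has label less than $j$. Consider the first visit to a label $k>i$, and suppose that all particles have moved by then. The current profile satisfies $y_k=\underline y_k$ and, for $k-N+1<j\le k$,
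$$y_{j-1}=\max\big(\underline y_j,\ \max\{v\le y_j:(j,v)\text{ is flagged}\}\big).\tag{2.5}$$
Indeed, $y_{j-1}$ is the value that $y_j$ had when the label last went from $j-1$ to $j$, and particle $j$ has met no flag since. That value is $\underline y_j$ if this was the first visit to $j$. Otherwise it is flagged and at least $\underline y_j$.

Let $k$ be the first record of the first skeleton after all its heights exceed $h+2M$. Its heights are then at most $h+CN$. The values $\underline y_j$ of the two skeletons agree whenever one of them has height at least $h$. In particular they have the same $y_k$ at their first visits to $k$. This label exceeds both initial labels, by tameness and because a new cell has label at most $k-N$. All heights of both profiles then exceed $h+M$, and (2.5) shows by downward induction that the profiles agree. ∎

## 3 First passage percolation on the cylinder

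In this section we estimate the cost of crossing a slab of height $aN^{3/2}$ for small $a$. This already gives the lower bound in Theorem 1.1.

### 3.1 Input from the plane

Set
$$f=\frac{1-\alpha}\mu-\alpha>0,\qquad\chi=\frac{\alpha\mu^2}{1-\alpha}\in(0,\mu).$$
A path gains height $\Delta\eta=\mu n-m$. Where $\varphi>0$, we have
$$\varphi(n,m)-f\Delta\eta=\Big(\sqrt{\alpha\mu n}-\sqrt{(1-\alpha)m/\mu}\Big)^2,$$
so $f\Delta\eta$ is the tangent plane to $\varphi$ along the direction $m=\chi n$. We use the coordinates
$$x(j,v)=\frac{v-\chi j}{(\mu-\chi)N},\qquad\theta(z)=\frac{\eta(z)}{N^{3/2}}.$$
On the cylinder, $x$ is defined modulo one. Along a path, $\Delta x$ denotes the displacement in $\mathbb Z^2$.

Let $f_N=f-1/((\mu-\chi)N)$. The **cost** of a path is
$$W=\frac{e-n/N-f_N\Delta\eta}{\sqrt N}=\frac{e-f\Delta\eta+\Delta x}{\sqrt N}.$$
In terms of $u=(J/N-f_N\eta)/\sqrt N$, Proposition 2.2 says that $u(z')\le u(z)+W$ along paths of new cells, with equality on tight paths. On $\mathcal G$, every return satisfies
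$$W\ge(cn-C\log^2N)/\sqrt N.\tag{3.1}$$

Now give $\mathbb Z^2$ independent flags, and let $W^*(p,q)$ be the least cost of a path from $p$ to $q$. Dauvergne & Virág [DV21] proved that the Seppäläinen–Johansson model converges to the directed landscape $\mathcal L$ in the directions $0<m/n<(1-\alpha)/\alpha$. For the direction $\chi$ and in our coordinates, this reads as follows.

> There are $\kappa_1,\kappa_2>0$ such that $W^*$, as a function of the coordinates $(x,\theta;x',\theta')$ of its arguments, converges in law to $-\kappa_1\mathcal L(\kappa_2x,\theta;\kappa_2x',\theta')$, uniformly on compact subsets of $\{\theta<\theta'\}$.

Another choice of transversal axis only changes $\theta$ by $O(N^{-1/2})$ on compact sets, and the term $\Delta x/\sqrt N$ is negligible.

We use two properties of $\mathcal L$ from [DOV22]. First, by Corollary 10.7 there, for bounded times $|\mathcal L+\Delta x^2/\Delta\theta|$ is at most a finite random constant times $\log^2(2+|x|+|x'|)$. Put $\kappa=\kappa_1\kappa_2^2$. For every $\varepsilon>0$ there is thus $K_0$ such that, for all $R,\delta>0$ and $N$ large, with probability at least $1-\varepsilon$,
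$$\big|W^*(p,q)-\kappa\Delta x^2/\Delta\theta\big|\le K_0\log^2(2+|x(p)|+|x(q)|)\tag{3.2}$$
for all $p,q\in\{|x|\le R,\ |\theta|\le2\}$ with $\Delta\theta\ge\delta$.

Second, $\mathcal L(0,0;0,\tau)/\tau^{1/3}$ has the GUE Tracy–Widom law. So there is $c_0>0$ such that, for every $\tau>0$,
$$\mathbb P\big(W^*(p,q)\le-\tau^{1/3}\big)\to2c_0\qquad\text{when }\Delta x\to0\text{ and }\Delta\theta\to\tau.\tag{3.3}$$

### 3.2 Thin slabs

**Lemma 3.1 (Paths in a thin slab).** *Fix $0<\varepsilon<\min(c_0,1/4)$. For every large enough integer $A$, setting $a=A^{-2}$, and for every $\delta>0$, the following hold on the cylinder with probability at least $1-\varepsilon$.*

1. *Every path within $\{-a\le\theta\le2a\}$ has $W\ge A(|\Delta x|/2-1/10)$.*
2. *If $p,q\in\mathbb Z^2$ lie in $\{0\le\theta\le3a/2\}$, with $\Delta\theta\ge\delta a$ and $\Delta x^2\le2\Delta\theta$, then they are joined by a path with $W\le A/100$ on which $|x-x(p)|\le0.3$.*

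*Moreover, fix $\tau\in(0,a]$, and let $p,q\in\{0\le\theta\le3a/2\}$ have $x=O(1/N)$ and $\Delta\theta\to\tau$. With probability at least $c_0$, they are joined within $\{|x|\le0.4\}$ by a path with $W\le-\tau^{1/3}$.*

*Proof.* We first work in the plane, on the event (3.2) with $\varepsilon/10$ in place of $\varepsilon$. Let $o_\pm$ be cells at $x=\mp A/(2\kappa)$ and $\theta=-1$, up to rounding. Since $A^2a=1$, every $z$ in the box $\{|x|\le1,\ -a\le\theta\le2a\}$ satisfies
$$W^*(o_\pm,z)=\frac{A^2}{4\kappa}\pm Ax(z)+O(1+K_0\log^2A).$$
For $A$ large, the triangle inequality shows that every path with both ends in the box has
$$W\ge A(|\Delta x|-1/100).\tag{3.4}$$

Let $p,q$ be as in item 2, with $|x(p)|\le0.05$. Then (3.2) gives $W^*(p,q)\le A/100$ for $A$ large. Suppose that an optimal path leaves $\{|x-x(p)|\le0.3\}$. Its first cell outside lies in the box: its column is between those of $p$ and $q$, and $\eta=(\mu-\chi)(Nx-j)$. Applying (3.4) before and after this cell gives $W\ge0.28A$, a contradiction. The same reasoning confines the optimal path in (3.3).

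The strip $\{|x-x_0|\le0.4\}$ embeds in the cylinder, so its flags can be extended to an independent planar field. Taking $x_0=0$ proves the last assertion. Taking the ten values $x_0=0,0.1,\dots,0.9$ proves item 2.

For item 1, cut the path each time $x$ has moved by at least $0.1$ since the previous cut. Each piece lies in one of the ten strips. By (3.4), complete pieces cost at least $0.09A$ and the last one at least $-0.01A$. Summing gives the claim. ∎

By translation invariance, the lemma holds at every height. A **slab** is a set $\Sigma=\{h\le\eta<h'\}$. A **crossing** of $\Sigma$ is a path from $\ell_h$ to $\ell_{h'}$ whose cells, except the last, lie in $\Sigma$. Its cost depends only on the flags in $\Sigma$.

A path from the bottom line to the top line of a stack of slabs splits into one crossing of each slab and one return on each line. To see this, cut it at its first visit to each line, and at its last visit to that line before reaching the next one. On the top line, the return runs to the end of the path. By (3.1), on $\mathcal G$ each of these returns costs at least $-o(1)$.

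**Lemma 3.2 (Buffers).** *For $A$ large there is $K$ such that, with probability at least $1/2$, the slab $\Sigma$ with $h'-h=aN^{3/2}$ and $0\le h\le N^{3/2}$ is a **buffer**, in the following sense.*

1. *All its crossings cost at least $-A$.*
2. *Any $p\in\ell_h$ and $q\in\ell_{h'}$ whose $x$-coordinates are within $1/A$ modulo one are joined in $\Sigma\cup\ell_{h'}$ by a path that costs at most $K$, even if the flags on $\ell_{h'}$ are erased.*

*This event depends only on the flags in $\Sigma$.*

*Proof.* Work on $\mathcal G$ and on the event of Lemma 3.1, which gives item 1. Split the path of Lemma 3.1(2) into a return, a crossing and a return. The crossing costs between $-A$ and $A/100+o(1)$. By (3.1), the two returns therefore have $O(A\sqrt N)$ steps. Replace them by the corresponding pieces of the staircases $\ell_h$ and $\ell_{h'}$, which cost $O(A)$ whatever the flags. ∎

### 3.3 A jam is remembered

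*Proof of Theorem 1.1(1).* Start from $y_0=\dots=y_{N-1}=0$ with label $-1$. Work on $\mathcal G$ and on the event of Lemma 3.1, with $\delta=c_1/4$.

Every tight path starts at $p=(-1,0)$, where $x=o(1)$ and $u=o(1)$. Consider cells $z$ with $\delta a+o(1)\le\theta(z)\le3a/4$. If $x(z)=1/2+O(1/N)$ modulo one, then Lemma 3.1(1) gives $u(z)\ge0.15A-o(1)$. If $x(z)=O(1/N)$, then Lemma 3.1(2) gives $u(z)\le0.01A+o(1)$. Here the path is made of new cells, because old cells with $j<0$ have $x\le-1$.

At time $t=\lfloor aN^{5/2}/2\rfloor$, the number of moves is between $c_1t$ and $t$ with overwhelming probability. All particles then have heights in the above range. Let $O$ be the difference between the largest and the smallest height. Choose a filled cell $z_1$ of the first kind within distance $O(1)$ below the smallest height. Choose an unfilled cell $z_2$ of the second kind within distance $O(1)$ above the largest. Tameness gives $\lambda(z_1)\le\lambda(z_2)+N$, whence
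$$A\sqrt N/10\le\sqrt N\,(u(z_1)-u(z_2))\le f\,O+C.$$
So $O\ge A\sqrt N/(20f)$ with probability at least $1-\varepsilon-o(1)$.

Under $\pi$ the configuration is uniform. Then $O$ is at most a constant times the maximal discrepancy of the number of particles in an arc, so $O/\sqrt N$ is tight. Letting $A\to\infty$ and then $\varepsilon\to0$ proves the claim, as $d$ is nonincreasing. ∎

## 4 The lifted TASEP forgets its initial state

We now prove the upper bound. We first find an event of positive probability on which all low starts merge. We then arrange for the merging to occur at the same time for the two chains.

### 4.1 An unrivalled crossing

**Lemma 4.1 (Birth of a cheap crossing).** *Fix $A$ large and $K'>0$. There is $c>0$ such that, for $N$ large and some $w\le0$, the following holds with probability at least $c$. A given slab of height $aN^{3/2}$ has a crossing of cost at most $w$, but does not have two disjoint crossings of cost at most $w+K'$.*

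*Proof.* Let $\Pi(w)$ be the probability that some crossing costs at most $w$. This event is increasing in the flags. The BK inequality [BK85] bounds the probability of two disjoint such crossings by $\Pi(w)^2$. It thus suffices to find $w$ with
$$\Pi(w)\ge2c\qquad\text{and}\qquad\Pi(w+K')^2\le\Pi(w)/2.$$

Lemma 3.1(1) gives $\Pi(-A)\le1/4$. For a lower bound, divide the slab into $k$ equal slabs and choose a cell with $x=O(1/N)$ on each of the $k+1$ lines. Apply the last assertion of Lemma 3.1 to consecutive cells. These events involve disjoint sets of columns of one embedded strip, so they are independent. With probability at least $c_0^k$ we obtain a path of cost at most $-a^{1/3}k^{2/3}$. On $\mathcal G$, removing its two returns leaves a crossing that costs at most $o(1)$ more. Hence
$$\liminf_N\Pi(-R)\ge\exp(-C_AR^{3/2})\qquad\text{for every }R\ge1.\tag{4.1}$$

Put $w_k=-A-kK'$. If $\Pi(w_k)<2\Pi(w_{k-1})^2$ for all $1\le k\le k_0$, then $2\Pi(w_{k_0})\le2^{-2^{k_0}}$. For a large enough $k_0$, independent of $N$, this contradicts (4.1). So $\Pi(w_{k-1})^2\le\Pi(w_k)/2$ for some $k\le k_0$, and $\Pi(w_k)\ge\Pi(w_{k_0})$ is bounded below by (4.1). ∎

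**Proposition 4.2 (The cheap crossing takes over).** *For every $s>0$ there are $c>0$ and an event of probability at least $c$ on which any two low starts merge, each within $sN^{5/2}$ moves. On this event, each of them fills before merging a cell with*
$$D\ge cN^{5/2}\qquad\text{and}\qquad J\le(f+o(1))D.\tag{4.2}$$

*Proof.* Choose $A$ so large that $(2A+2)a\le s$. Starting at height $N^{4/3}$, stack $2A+1$ slabs of height $aN^{3/2}$. We require that the middle slab satisfy Lemma 4.1 with $K'=2AK+2A^2+1$, and that all the others be buffers. These events are independent. After intersecting with $\mathcal G$, they still have probability bounded below.

The $A$ buffers on either side allow any displacement around the cylinder. Hence any cell $p$ of the bottom line is joined to any cell $z$ of the top line, through the cheap crossing, at cost at most $w+2AK$. For every low start,
$$u(z)\le u(p)+w+2AK.\tag{4.3}$$

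Take a tight path to $z$, and let $p$ be its last cell on the bottom line. By (4.3), the part after $p$ costs at most $w+2AK$. Split this part into crossings and returns. The buffer crossings cost at least $-2A^2$ in total, and the returns at least $-o(1)$. So its crossing of the middle slab costs at most $w+K'$.

Now take two low starts and any two cells $z,z'$ of the top line. Consider a tight path to $z$ for the first start and a tight path to $z'$ for the second. Their middle crossings cannot be disjoint, so they share a cell $q$. As in (2.4),
$$(\lambda-\lambda')(z)\ge(\lambda-\lambda')(q)\ge(\lambda-\lambda')(z').$$
Since $z$ and $z'$ are arbitrary, $\lambda-\lambda'$ is constant on the top line. Lemma 2.3 shows that the starts merge, and the number of moves is at most $(2A+2)aN^{5/2}$.

Finally, a cell $z$ of the top line has $D(z)=(1+o(1))N\eta(z)$. By (2.2) we have $J=O(N^{7/3})$ on the bottom line, so (4.3) gives (4.2). ∎

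### 4.2 Controlling the delay

Given the flags, the expected number of steps of the original chain before $z$ is filled is $D(z)+Q(z)/\beta$. If $\xi$ and $\xi'$ merge at $z$, define their **delay** by
$$\sigma(\xi,\xi')=D(z)-D'(z)+\big(Q(z)-Q'(z)\big)/\beta.$$
It does not depend on the merging cell, and it is additive: $\sigma(\xi,\xi'')=\sigma(\xi,\xi')+\sigma(\xi',\xi'')$.

We can adjust the delay by renumbering the particles. Let $b=\lceil N^{1/8}\rceil$. For $\xi=(y,i)$ and $|r|\le N$, let $\xi_r$ have profile $j\mapsto y_{j+rb}+rb$ and label $i-rb$. It represents the same state as $\xi$. Its old cells are those of $\xi$ translated by $(-rb,rb)$, and this translation preserves the law of the flags. Every state has a start with heights in $[0,CN]$, and then all the $\xi_r$ are low.

Call a state **regular** if the heights of particles $j$ and $k$ differ by at most $N^{1/10}$ whenever $|j-k|\le N^{1/7}$. Under $\pi$, the gaps are independent geometric variables of mean $\mu$, conditioned on an event of polynomial probability. So regularity is overwhelming under $\pi$.

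**Lemma 4.3 (Renumbering shifts the delay).** *Let $\xi$ represent a regular state, with heights in $[0,CN]$. With overwhelming probability, whenever $r<r'$ and $\xi_r,\xi_{r'}$ merge at a cell of height at most $N^2$,*
$$c\,(r'-r)bL\le\sigma(\xi_r,\xi_{r'})\le C\,(r'-r)bL.$$

*Proof.* Work on $\mathcal G$. Fix a cell $z$ that is new for $\xi_{r'}$. We first compare two consecutive starts, with profiles $y\le y^+$ and label gains $J,J^+$. Exactly $bL$ cells are old for $y^+$ and new for $y$. By Hoeffding's inequality we may assume that $(\alpha+o(1))bL$ of them are flagged. We may also assume that every horizontal segment of $n\le N^{1/7}$ cells in $\{|\eta|\le N^2\}$ has at least $\alpha n-N^{1/10}$ flags. We claim that
$$-2N\le J(z)-J^+(z)\le(1-\alpha+o(1))\,bL/\mu.\tag{4.4}$$

For the lower bound, take a tight path to $z$ for $y$. Its final stretch of cells that are new for $y^+$ begins at a cell $p$ whose right neighbour is old for $y^+$. By Proposition 2.2,
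$$J^+(z)-J(z)\le J^+(p)-J(p)\le2N.$$

For the upper bound, take a tight path to $z$ for $y^+$. It starts at some $p=(j,v)$ with $v=y_{j+1+b}+b$. Let $j'$ be the first index with $y_{j'}\ge v$. Regularity gives $j'-j\le(1+o(1))\,b(1+1/\mu)$. The horizontal path from $(j'-1,v)$ to $p$ is new for $y$, and $J(j'-1,v)\le N$. Since $N(1+1/\mu)=L/\mu$, we obtain $J(p)\le(1-\alpha+o(1))bL/\mu$. Finally $J(z)-J^+(z)\le J(p)+N$, which proves (4.4).

Now let $z$ be the merging cell, and write $\Delta$ for differences between $\xi_r$ and $\xi_{r'}$ at $z$. Then $\Delta D=(r'-r)bL$ and $\Delta F=(\alpha+o(1))\Delta D$. Summing (4.4) gives
$$-o(\Delta D)\le\mu\,\Delta J\le(1-\alpha+o(1))\Delta D.$$
By (2.1), $\beta\sigma$ equals $(1+o(1))\Delta D+\Delta J$ in the direct case, and $(1+o(1))\Delta D-\mu\Delta J$ in the mirrored case. Both lie between $c\Delta D$ and $C\Delta D$. ∎

Set $\Lambda=CbL=O(N^{9/8})$, with $C$ the constant of this lemma. Fix $s>0$. Let $E(\xi,\xi')$ be the event that $\xi$ and $\xi'$ merge at a cell where
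$$D,D'\le sN^{5/2},\qquad Q,Q'\ge N^{12/5},\qquad|\sigma(\xi,\xi')|\le\Lambda.$$
Let $t=\lceil C_2sN^{5/2}\rceil$, where $C_2$ is large and depends only on $\rho$ and $\alpha$. Write $\nu(\xi)$ for the conditional law of $X_t$ given the flags.

**Lemma 4.4 (A small delay is invisible).** *For low starts, on $E(\xi,\xi')$ we have $\|\nu(\xi)-\nu(\xi')\|_{\rm TV}=o(1)$, uniformly.*

*Proof.* Say $Q\ge Q'$. The starts are low, so $|D-D'|=O(N^{9/4})$, and hence $Q-Q'=O(N^{9/4})$. The two chains reach the merging move at times $D+S+\widetilde S$ and $D'+S'$. Here $S$ and $S'$ are sums of $Q'$ geometric variables, and $\widetilde S$ is an independent sum of $Q-Q'$ of them.

The variable $D+\widetilde S-D'$ has mean $\sigma$ and standard deviation $O(N^{9/8})$. The law of $S$ is unimodal with atoms $O(N^{-6/5})$. The laws of the two times are thus at distance $O(N^{9/8-6/5})=o(1)$.

Couple the times to be equal, and use the same durations afterwards. By (2.2) and the choice of $C_2$, they are smaller than $t$ with probability $1-o(1)$. ∎

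### 4.3 Proof of the upper bound

*Proof of Theorem 1.1(2).* Constants may now depend on $s$, except $C_2$. We may assume that $C_2\ge2/c_1$.

**Step 1: reaching a regular state.** Drive a chain from any state and a stationary chain with the same flags. With probability at least $c$, they merge within $sN^{5/2}$ moves by Proposition 4.2. With probability $1-o(1)$, the first chain has made between $sN^{5/2}$ and $t$ moves at time $t$. Its configuration is then one of those visited by the stationary chain in its first $N^3$ steps. These are all regular with probability $1-o(1)$. So $X_t$ is regular with probability at least $c-o(1)$, whatever $X_0$.

**Step 2: some renumbering works.** Let $\zeta,\zeta'$ be regular, with starts $\xi,\xi'$ of heights in $[0,CN]$. Define
$$Z=\sum_{|r|\le N}\mathbf 1_{E(\xi,\xi'_r)},\qquad Z'=\sum_{|r|\le N}\mathbf 1_{E(\xi_{-r},\xi')}.$$
By additivity of the delay and Lemma 4.3, there is a constant $R_0$ such that $Z\le R_0$ and $Z'\le R_0$ with overwhelming probability.

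We claim that $\mathbb P(Z\ge1)\ge c$. On the event of Proposition 4.2, all the starts involved merge within $sN^{5/2}$ moves. The flags met by a skeleton are independent, so we may assume that $F=(\alpha+o(1))D$ at the cells of (4.2). By (2.1), at these cells
$$Q\ge(\alpha-o(1))D\quad\text{in the direct case,}\qquad Q\ge(1-\alpha-\mu f-o(1))D\quad\text{in the mirrored case.}$$
Since $1-\alpha-\mu f=\alpha\mu>0$, in both cases $Q\ge N^{12/5}$ at merging.

Next, $|\sigma(\xi,\xi')|\le CN^2$. Indeed, the initial profiles differ by $O(N^2)$ cells, which bounds the differences of $D$ and of $F$. The difference of $J$ is $O(N^2)$ on a line of height $O(N)$ by (2.2), and hence above it by Lemma 2.3.

By Lemma 4.3, the sequence $r\mapsto\sigma(\xi,\xi'_r)$ has increments between $cbL$ and $\Lambda$. It is therefore negative at $r=-N$ and positive at $r=N$. One of its values lies in $[-\Lambda,\Lambda]$, which proves the claim.

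**Step 3: mass transport.** The successful $r$ depends on the flags, so selecting it would bias the second chain. We sum over $r$ instead, and define two measures on states:
$$\mathfrak m=\frac1{R_0}\sum_{|r|\le N}\mathbb E\big[\mathbf 1_{E(\xi,\xi'_r)}\,\nu(\xi)\big],\qquad\mathfrak m'=\frac1{R_0}\sum_{|r|\le N}\mathbb E\big[\mathbf 1_{E(\xi,\xi'_r)}\,\nu(\xi'_r)\big].$$
They have the same mass $\mathbb E[Z]/R_0$, which lies between $c/R_0$ and $1+o(1)$. By Lemma 4.4 they are at distance $o(1)$.

We have $\mathfrak m=\mathbb E[Z\,\nu(\xi)]/R_0$. Translating the flags by $(rb,-rb)$ in the $r$-th term gives $\mathfrak m'=\mathbb E[Z'\,\nu(\xi')]/R_0$. Since $Z,Z'\le2N+1$ always, and $Z,Z'\le R_0$ with overwhelming probability, we get
$$\mathfrak m\le P^t(\zeta,\cdot),\qquad\mathfrak m'\le P^t(\zeta',\cdot),$$
up to measures of mass $o(1)$. Therefore
$$\|P^t(\zeta,\cdot)-P^t(\zeta',\cdot)\|_{\rm TV}\le1-c/R_0+o(1),$$
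uniformly over regular states.

**Conclusion.** From arbitrary states, run two chains independently for $t$ steps. By Step 1, both are regular with probability bounded below. By Step 3, they can then be coupled with probability bounded below within $t$ further steps. This gives the required bound at time $2t$, and so at all later times. Since $2t\sim2C_2sN^{5/2}$ and $s$ is arbitrary, the theorem follows. ∎

## References

[BBJ17] A. Bacher, O. Bodini, A. Jacquot. Efficient random sampling of binary and unary-binary trees via holonomic equations. *Theoret. Comput. Sci.* 695 (2017).

[BHS22] R. Basu, C. Hoffman, A. Sly. Nonexistence of bigeodesics in planar exponential last passage percolation. *Comm. Math. Phys.* 389 (2022).

[BK85] J. van den Berg, H. Kesten. Inequalities with applications to percolation and reliability. *J. Appl. Probab.* 22 (1985).

[CM26] N. Curien, C. Marzouk. Rémy's diffusion on Brownian trees. arXiv:2606.27035.

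[DOV22] D. Dauvergne, J. Ortmann, B. Virág. The directed landscape. *Acta Math.* 229 (2022).

[DV21] D. Dauvergne, B. Virág. The scaling limit of the longest increasing subsequence. arXiv:2104.08210.

[EGK25] F. H. L. Essler, J. Gipouloux, W. Krauth. Lifted TASEP: long-time dynamics, generalizations, and continuum limit. *SciPost Phys. Core* 8, 063 (2025).

[EK24] F. H. L. Essler, W. Krauth. Lifted TASEP: a solvable paradigm for speeding up many-particle Markov chains. *Phys. Rev. X* 14 (2024); arXiv:2306.13059.

[METK25] B. Massoulié, C. Erignoux, C. Toninelli, W. Krauth. Velocity trapping in the lifted TASEP and the true self-avoiding random walk. arXiv:2503.10575.

[Sep98] T. Seppäläinen. Exact limiting shape for a simplified model of first-passage percolation on the plane. *Ann. Probab.* 26 (1998).

[SS22] D. Schmid, A. Sly. Mixing times for the TASEP on the circle. arXiv:2203.11896.

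[TW98] B. Tóth, W. Werner. The true self-repelling motion. *Probab. Theory Related Fields* 111 (1998).
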